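# Exact Mobility Edges in One-Dimensional Potentials with Correlated Disorder: The Threshold $E_c=\sqrt2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Born approximation, a gap in the power spectrum of a weak site potential produces mobility edges at any prescribed energies $\pm E_c$. We prove that the window $|E|<E_c$ can be made exactly transparent if and only if $E_c<\sqrt2$. For $E_c\ge\sqrt2$, the Lyapunov exponent averaged over the window is at least a constant times the fourth power of the disorder, whatever the statistics. For $E_c<\sqrt2$, we construct mixing potentials with purely absolutely continuous spectrum between the edges and positive Lyapunov exponent at almost every energy outside. This includes the edges $E=\pm1$ proposed by Izrailev and Krokhin.

PACS numbers: 72.15.Rn, 71.23.An

Independent disorder localizes every state of a 1D chain, but correlations can suppress backscattering. Izrailev and Krokhin [1] used the fact that, at second order, the inverse localization length is proportional to the power spectrum of the potential. They concluded that a gap in this spectrum creates mobility edges at any chosen energies, and gave the transparent window $|E|<1$ as an example (see also [2]). For the ensembles studied since, higher orders restore localization [3–6], and such edges are now called "effective". Those calculations fix the statistics in advance. They leave open whether the higher correlators can be chosen to make the edges exact. In this Letter we show that they can precisely when the window holds less than half of the states.

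We study the tight-binding equation $H\psi=E\psi$, written as

$$\psi_{n+1}+\psi_{n-1}=(E+V_n)\psi_n ,\tag{1}$$

with Lyapunov exponent $\Lambda(E)\ge0$. Put $E=2\cos\mu$ and $\theta=2\mu\in(0,2\pi)$. The interval $J(s)=[s,2\pi-s]$ corresponds to $|E|\le2\cos(s/2)$. We define $q_c\in(0,\pi)$ by $E_c=2\cos(q_c/2)$.

A *weak family* consists of stationary ergodic potentials $V=\epsilon v^\epsilon$, $\epsilon\to0$, with $v^\epsilon$ uniformly bounded. The law of $v^\epsilon$ may depend on $\epsilon$ in any way. Its power spectrum is defined by $\langle v^\epsilon_0v^\epsilon_k\rangle=\int e^{ik\theta}dS^\epsilon(\theta)$. For $dS=\varphi\,d\theta/2\pi$, the Born formula of [1] is

$$\Lambda\approx\frac{\epsilon^2\varphi(\theta)}{8\sin^2\mu}.\tag{2}$$

Accordingly, we say that a family has *Born edges* $\pm E_c$ if every weak limit point of $S^\epsilon$ is supported in $[-q_c,q_c]$ and gives positive weight to every interval $(s,q_c)$, $s<q_c$.

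We write $\nabla h_n=h_{n+1}-h_n$. The *frequencies* of a polynomially bounded sequence are the points, modulo $2\pi$, of the support of its Fourier transform. For smooth periodic $g$, the filter $g(D)$ multiplies $e^{inp}$ by $g(p)$. It is a convolution with a rapidly decreasing kernel.

We start from a lower bound that requires no information on the statistics. Let $\chi\ge0$ be smooth, with compact support in $(-2,2)$. Set

$$\Phi(x)=\int\chi(E)\ln|E-x|\,dE,\qquad R_n=\Phi'(H)_{nn}.$$

**Lemma 1.** *There is $c_\chi>0$ such that every ergodic potential with $|V_n|\le1$ satisfies*

$$\int\chi\Lambda\,dE\ge c_\chi\langle R_0^2\rangle.\tag{3}$$

*Proof.* The functional $\operatorname{tr}X=\langle X_{00}\rangle$ is a trace on bounded shift-covariant operators. The Thouless formula [7] gives $\int\chi\Lambda\,dE=\operatorname{tr}\Phi(H)$. The potential $V+xR$, $0\le x\le1$, is also bounded and ergodic, so $\operatorname{tr}\Phi(H-xR)\ge0$.

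Cut off $\Phi$ outside a large interval and write it as a Fourier integral. Duhamel's formula gives $\partial_x\operatorname{tr}e^{ip(H-xR)}=-ip\operatorname{tr}(Re^{ip(H-xR)})$. By the Cauchy–Schwarz inequality, the second derivative has modulus at most $p^2\operatorname{tr}R^2$. Hence

$$0\le\operatorname{tr}\Phi(H)-(x-Cx^2)\langle R_0^2\rangle,$$

and a small fixed $x$ gives (3). ∎

The next lemma compares (3) at $E$ and $-E$.

**Lemma 2.** *Let $I=-I\subset(-2,2)$ be open, and let $\mathcal J$ be the corresponding set of $\theta$. Suppose that, along a sequence $\epsilon\to0$, $v^\epsilon$ converges in law to $v$ and the integral of $\Lambda$ over every compact subset of $I$ is $o(\epsilon^4)$. Write $v=\nabla h$. Then almost surely $h$ has no frequency in $\mathcal J$, and $h^2$ has none in $\mathcal J\setminus\{\pi\}$.*

*Proof.* The Fourier representation of $\Phi'$ gives a Dyson expansion of $R_n$ in $\epsilon$ with uniform remainder. Its coefficients are continuous under bounded pointwise convergence of $v$, so they can be computed for finitely supported $v$. For such $v$,

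$$R_n=-\int\chi\operatorname{Re}(E+i0-H)^{-1}_{nn}\,dE,$$

and the free Green function is $e^{-i\mu|n-m|}/(2i\sin\mu)$. We find $R_n=\epsilon R_n^{(1)}+\epsilon^2R_n^{(2)}+O(\epsilon^3)$, where

$$\begin{aligned}R^{(1)}_n&=-\sum_m v_m\int\chi\,\frac{\cos[\theta(n-m)]}{4\sin^2\mu}\,dE,\\ R^{(2)}_n&=\sum_{m,l}v_mv_l\,\rho(\operatorname{diam}\{n,m,l\}),\qquad \rho(j)=-\int\chi\,\frac{\sin j\theta}{8\sin^3\mu}\,dE.\end{aligned}\tag{4}$$

Replacing $\chi(E)$ by $\chi(-E)$ preserves $R^{(1)}$ and reverses the sign of $R^{(2)}$. By Lemma 1, both $\epsilon R^{(1)}\pm\epsilon^2R^{(2)}$ are $o(\epsilon^2)$ in root mean square. Thus $R^{(1)}=R^{(2)}=0$ almost surely for the limit $v$. By linearity and separability, this holds simultaneously for all test functions $\chi$ on $I$.

The first identity says that $v$, and hence $h$, has no frequency in $\mathcal J$. To use the second, consider $R^{(2)}_{n+1}-R^{(2)}_n$ and put $\Gamma_j=(h_j-h_{n+1})^2$. Pairs $m,l\le n$ with minimum $j$ contribute $\nabla\rho(n-j)(\Gamma_j-\Gamma_{j+1})$. Since $\rho$ is odd, pairs $m,l>n$ with maximum $j$ contribute the same expression. The other pairs contribute nothing. Therefore

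$$\nabla R^{(2)}_n=-\big[\nabla\rho*\nabla(h^2)\big]_n+2h_{n+1}\big[\nabla\rho*v\big]_n .\tag{5}$$

The last term vanishes by the first identity. Up to a constant factor, the Fourier transform of $\rho$ is an arbitrary real odd test function on $\mathcal J$. It can be chosen nonzero at any point other than $\pi$, and the claim follows. ∎

Thus transparency at both $E$ and $-E$ imposes a quadratic condition that is invisible in (2). For a wide window it is incompatible with Born edges.

**Theorem 1.** *Let $\sqrt2\le E_c<2$. For every weak family with Born edges $\pm E_c$ there is $E'<E_c$ such that*

$$\liminf_{\epsilon\to0}\ \epsilon^{-4}\int_{-E'}^{E'}\Lambda\,dE>0 .$$

*Proof.* Otherwise, a diagonal subsequence satisfies the hypotheses of Lemma 2 with $I=(-E_c,E_c)$. Here $q_c\le\pi/2$. For a nonzero realization, regard $\hat h$ as a distribution on the real line with support in $[-q_c,q_c]$. The support is symmetric. Let $s$ be its maximum.

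By the Titchmarsh–Lions theorem [8], the maxima of the supports add when two nonzero compactly supported distributions are convolved. If $s<\pi/2$, then $\hat h*\hat h$ is supported in $(-\pi,\pi)$, so $2s$ is a frequency of the sequence $h^2$. Lemma 2 forces $s\le q_c/2$.

If $s=q_c=\pi/2$, then $\hat h*\hat h$ vanishes on $(\pi/2,\pi)$ and has a nonzero part at $\pi$. This part depends only on $\hat h$ near $\pi/2$. There $\hat h$ agrees with the transform of a bounded function, because $v$ is bounded. So the part at $\pi$ is a simple atom $c^2\delta_\pi$, $c\neq0$. Then

$$(\hat h-c\delta_{\pi/2})*(\hat h+c\delta_{\pi/2})$$

vanishes above $\pi/2$. One factor has $\pi/2$ in its support, so the other vanishes above $0$. Hence $\pi/2$ is the only positive frequency of $h$.

In both cases $v$ has no frequency in $(q_c/2,q_c)$. The limiting power spectrum gives this interval no weight, which is a contradiction. ∎

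Fourth-order terms were calculated for particular ensembles in [3–6]. Theorem 1 shows that no choice of statistics removes them from a wide window. The proof of Lemma 1 combines two known ideas: the diagonal Green function is the functional derivative of the Floquet exponent [9], and a smooth nonnegative function bounds the square of its gradient (Glaeser's inequality).

Periodic examples show what changes for $E_c<\sqrt2$: the lattice can fold the frequency $2s$ back into $[-s,s]$. This happens for $h_n=\cos(2\pi n/3+t)$, with $s=2\pi/3$ and window $|E|<1$. Folded harmonics can also cancel. For $h_n=2\cos t_n-\cos3t_n$ with $t_n=4\pi n/7+t$, one finds

$$h_n^2=\tfrac52-2\cos4t_n+\tfrac12\cos6t_n ,$$

and both sequences have frequencies in $[-4\pi/7,4\pi/7]$. The borderline $s=\pi/2$ is represented by the periodic potential $(0,\epsilon,0,-\epsilon)$, whose central gap is closed (see [10] on closed gaps).

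We now turn to the inverse problem. Exact mobility edges are known for special quasiperiodic chains [11]. Avila [12] obtained absolutely continuous spectrum for ergodic potentials that are not almost periodic, by slowly deforming periodic ones. We borrow the idea of slow deformation, and combine it with a Newton iteration of KAM type [13] that corrects the potential itself.

**Theorem 2.** *Let $0<E_c<\sqrt2$. There is a weak family with zero mean and Born edges $\pm E_c$ such that, for every sufficiently small $\epsilon$:*

*(a) $V$ is mixing and its power spectrum is absolutely continuous.*

*(b) For every realization and every $|E|\le E_c$, all solutions of (1) are bounded. Thus $\Lambda=0$ there, and the spectrum of $H$ in $(-E_c,E_c)$ is purely absolutely continuous.*

*(c) $\Lambda(E)>0$ for almost every $|E|>E_c$. The almost sure spectrum contains an interval $[-E_1,E_1]$, where $E_1>E_c$ does not depend on $\epsilon$.*

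We first generalize the example of period seven. Put $d=(q_c-\pi/2)/10>0$, choose $K\ge2$ so that $\nu<d$ below, and define

$$\nu=\frac{2\pi}{4K-1},\qquad q=K\nu=\frac\pi2+\frac\nu4,\qquad s_l=q+ld .\tag{6}$$

Then $s_8<q_c-d$. Unless stated otherwise, constants from now on depend only on these parameters. Let $Q_\pm(z)$ be the Taylor polynomials of degree $K-1$ of $(1-z)^{\pm1/2}$, and set

$$A_+(t)=e^{it}Q_+(e^{-4it}),\qquad A=2\operatorname{Re}A_+ .\tag{7}$$

For a linear phase $t_n=t_0+qn$, the factor $e^{-4it_n}$ has frequency $-\nu$. So $A_+(t_n)$ has the frequencies $\nu,2\nu,\dots,q$, and $|A_+|^2$ has frequencies in $[-q,q]$. Moreover, $A_+^2$ equals $e^{2it}-e^{-2it}$ plus harmonics with frequencies $2q-l\nu\in(0,q]$, where $K\le l\le2K-2$. The difference $e^{2it}-e^{-2it}$ is imaginary. Hence *every harmonic of $A$ and of $A^2$ has its frequency in $[-q,q]$.*

Now let the phase diffuse:

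$$t_{n+1}=t_n+q+\eta\omega_n \pmod{2\pi},\qquad h=\Pi(D)A(t).\tag{8}$$

Here $t_0$ is uniform on the circle, the $\omega_n$ are uniform in $[-1,1]$, and all are independent. The symbol $\Pi$ is real and even, equals 1 on $[-q,q]$, and is supported in $[-s_1,s_1]$. Fix also a real even symbol $P$ that vanishes on $[-s_1,s_1]$ and equals 1 on $J(s_2)$.

The next lemma says that the quadratic condition holds approximately and that its linearization can be solved.

**Lemma 3.** *We have $P(D)h^2=O(\eta)$. There is a linear map $\beta\mapsto k$ of real sequences such that $k$ has frequencies in $[-s_1,s_1]$ and, in both $\ell^\infty$ and $\ell^1$,*

$$\|k\|\le C\|\beta\|,\qquad\|P(D)(hk-\beta)\|\le C\eta\|\beta\|.$$

*Proof.* Since $2q>\pi$, there is a real symbol $g$ supported in $[q,2q]$ with $g(\theta)+g(2\pi-\theta)=1$ on $J(s_1)$. Let $\Pi_+$ equal 1 on $[0,q]$ and have support in $[-d,s_1]$. Define

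$$T=g(D)\beta,\quad k_0=Te^{-it}Q_-(e^{-4it}),\quad k_+=\Pi_+(D)k_0,\quad k=2\operatorname{Re}k_+ .$$

Suppose first that the phase is linear, so that $h=A(t)$. The sequences $k_0$, $k_0-k_+$ and $k_+$ have frequencies in $[-q,q]$, $[-q,0]$ and $[-d,q]$, respectively. The polynomial $Q_+Q_--1$ contains only the powers $K,\dots,2K-2$. It follows that

$$A_+k_0-T,\qquad A_+(k_0-k_+),\qquad\overline{A_+}\,k_+$$

all have frequencies in $[-s_1,s_1]$. Hence $P(D)(hk)=P(D)(T+\bar T)=P(D)\beta$. Also $P(D)h^2=0$.

For the phase (8), evaluate the two expressions at site $n$ and replace every $t_m$ by $t_n+q(m-n)$. This changes $t_m$ by at most $\eta|m-n|$. All kernels decrease rapidly, so the errors are at most $C\eta$ and $C\eta\sum_m(1+|n-m|)^{-2}|\beta_m|$, respectively. ∎

To go beyond second order, we use the map for $u_n=\psi_n/\psi_{n-1}$. A pair $(u,V)$, with $V$ real and independent of $\theta$, has the error

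$$e_n(\theta)=u_{n+1}+u_n^{-1}-E-V_n .\tag{9}$$

We seek $e=0$ with $u$ close to the free solution $\zeta=e^{-i\theta/2}$.

Let $\Omega(s)$ be the closed disc with diameter $J(s)$, where $s_3\le s\le q_c$. For a sequence of functions put $\|F\|_r=\sup_n\|F_n\|_{C^r(J(s))}$. Every linear estimate below comes from a kernel dominated by a summable function of $n-m$. It therefore also holds in the *summable norms*, in which $\sum_n$ replaces $\sup_n$.

Put $w=\zeta^{-2}=e^{i\theta}$ and $(LY)_n=Y_{n+1}-wY_n$. For real $\theta$ and any smooth symbol $g$,

$$g(D)\alpha-g(\theta)\alpha=LY,\qquad Y=\frac{g(D)-g(\theta)}{e^{iD}-w}\,\alpha ,\tag{10}$$

and the last filter has a smooth symbol. If $\alpha$ has frequencies in $[-s',s']$ with $s'<s$, then $L^{-1}\alpha=(e^{iD}-w)^{-1}\alpha$ is holomorphic on $\Omega(s)$, with bounds polynomial in $1/(s-s')$.

Let $a=L^{-1}\nabla h$. For $k$ with frequencies in $[-s',s']$, let $\tilde a=L^{-1}\nabla k$. Since $a_{n+1}-h_{n+1}=wa_n-h_n$, and likewise for $\tilde a$ and $k$,

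$$L\big[(a-h)(\tilde a-k)\big]=(1-w)(hk-wa\tilde a).\tag{11}$$

Our initial pair is $V=\epsilon\nabla h$ and

$$u=\zeta+\epsilon a+\frac{\epsilon^2}{\zeta}\left[\frac{(a-h)^2}{1-w}-L^{-1}\big(1-P(D)\big)h^2\right].\tag{12}$$

For $u=\zeta+y$, Eq. (9) reads $e=Ly+wy^2/\zeta-V+O(y^3)$. By (11) and Lemma 3, the initial error on $\Omega(s_3)$ is

$$e=\epsilon^2\zeta^{-1}P(D)h^2+O(\epsilon^3)=O(\eta\epsilon^2+\epsilon^3).\tag{13}$$

Let $\epsilon\le\eta\le\kappa$. Call a holomorphic $u$ *admissible* on $\Omega(s)$ if $u_n-\zeta-\epsilon a_n$ has $C^6$ norm at most $\kappa\epsilon$ there, for all $n$. With $u^*(\theta)=\overline{u(\bar\theta)}$, define

$$\sigma_n=\frac{u_n^*-u_n}{2i},\qquad\lambda_n=\frac{u_n^*}{u_n},\qquad(\mathcal DY)_n=Y_{n+1}-\lambda_n\frac{\sigma_{n+1}}{\sigma_n}Y_n .$$

Then $\sigma_n=\sin\mu+O(\epsilon)$ and $\lambda_n=e^{i\phi_n}$, where $\phi_n=\theta+O(\epsilon)$ in $C^6$ and $\phi_n$ is real on $J(s)$. From (9),

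$$\lambda_n\frac{\sigma_{n+1}}{\sigma_n}=u_n^{-2}+\lambda_n\frac{e_n^*-e_n}{2i\sigma_n}.\tag{14}$$

So $\mathcal D$ is the linearization of (9), up to a term of the size of the error.

The difference $e^*-e$ does not depend on $V$, and the choice $V=\epsilon\nabla h$ shows that it is $O(\kappa\epsilon)$. Hence $\mathcal D=L+2\epsilon wa/\zeta+O(\kappa\epsilon)$. Together with (11), this gives

$$\mathcal D\left[\tilde a+\frac{2\epsilon(a-h)(\tilde a-k)}{\zeta(1-w)}\right]=\nabla k+\frac{2\epsilon}{\zeta}hk+O(\kappa\epsilon\|k\|)\tag{15}$$

in the norm $\|\cdot\|_6$, provided $s-s'\ge d$. Finally, define $\xi_0=1$ and $\xi_{n+1}=\xi_n/\lambda_n$.

**Lemma 4.** *Let $\kappa$ be small enough and $u$ admissible. For every $F$ with $\|F\|_6<\infty$ there are a real sequence $W$, independent of $\theta$, and a sequence of functions $Y$, both real-linear in $F$, such that*

$$\mathcal DY=W+F\ \text{ on }J(s),\qquad\|W\|+\|Y\|_2\le C\epsilon^{-1}\|F\|_6 .\tag{16}$$

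*If $F$ is summable, vanishes near the ends of $J(s)$, and satisfies $\sum_nF_n\xi_{n+1}/\sigma_{n+1}=0$, then $W=0$.*

*Proof.* We first remove the dependence of $F$ on $\theta$. Put $G_n=\zeta\sin\mu\,F_n/\sigma_{n+1}$. Extend $G_n$ and $\phi_n-\theta$ to the circle, using their Taylor polynomials of degree six at the endpoints times fixed cutoffs.

For $n\ne m$, the phase of $\xi_n/\xi_m$ divided by $m-n$ is $\theta+O(\epsilon)$ in $C^6$. Five integrations by parts give, in normalized $L^2$ of the circle,

$$|(f\xi_n,\xi_m)|\le C\|f\|_{C^5}(1+|n-m|)^{-5}.$$

For $f=1$ and $n\neq m$ there is an extra factor $\epsilon$. A Neumann series therefore inverts the Gram matrix of the $\xi_n$, and the inverse has the same decay.

The $\xi_n$ are also complete. To see this, first replace $\phi_n$ by $\theta$ for $|n|>N$, and deform the remaining phases linearly to $\theta$. Along the deformation, the map $(c_n)\mapsto\sum c_n\xi_n$ from $\ell^2$ to $L^2$ is norm continuous and uniformly bounded below. It is onto for the Fourier basis, and hence onto throughout. This gives $\sum_n|(f,\xi_n)|^2\ge\frac12\|f\|_{L^2}^2$ for the truncated phases. The inequality survives the limit $N\to\infty$ by dominated convergence for smooth $f$, and extends to all $f$ by density.

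We can therefore expand $G_n\xi_{n+1}=\sum_mc_{nm}\xi_{m+1}$, with $|c_{nm}|\le C\|F_n\|_{C^6}(1+|n-m|)^{-5}$. Define

$$\alpha_m=\sum_nc_{nm},\qquad X_l=\sum_{n,m}c_{nm}\frac{\xi_{m+1}}{\xi_l}\big(1_{n<l}-1_{m<l}\big).$$

Direct subtraction gives $G_l=\alpha_l+X_{l+1}-\lambda_lX_l$. The sum for $X_l$ has $O(j)$ terms with $|n-m|=j$, and in each of them the ratio $\xi_{m+1}/\xi_l$ has $C^2$ norm $O(j^2)$. Thus $\|\alpha\|+\|X\|_2\le C\|F\|_6$.

Write $\simeq$ for equality up to a term $\mathcal DY$ with $\|Y\|_2\le C\epsilon^{-1}\|F\|_6$ and a remainder of $\|\cdot\|_6$ norm at most $C\kappa\|\alpha\|$. Since $\mathcal D(\sigma X)_n=\sigma_{n+1}(X_{n+1}-\lambda_nX_n)$, we have shown that $F\simeq\alpha/\zeta$.

Take a real even symbol $g$ equal to $1/(2\sin\mu)$ on $J(\pi/2)$, and put $k'=-g(D)\operatorname{Im}\alpha$. We use $\nabla=L+w-1$, $w-1=2i\sin\mu/\zeta$, and $\mathcal D-L=O(\epsilon)$. Then (10) gives

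$$\nabla k'\simeq-i\operatorname{Im}\alpha/\zeta .$$

Next, take $k$ from Lemma 3 with $\beta=\frac12\operatorname{Re}\alpha$. By (15), and by (10) applied with the symbol $P$,

$$\epsilon^{-1}\nabla k\simeq-2hk/\zeta\simeq-\operatorname{Re}\alpha/\zeta .$$

So $W=\nabla(k'+k/\epsilon)$ satisfies $W+F\simeq0$. For small $\kappa$ the remainder has norm at most $\frac12\|F\|_6$. Repeating the procedure on the remainder and summing the geometric series gives (16).

Under the last hypothesis of the lemma, $\sum\alpha_m\xi_{m+1}=\sum G_n\xi_{n+1}=0$ on the whole circle. Then $\alpha=0$, there is no remainder, and $W=0$. ∎

We fix $\kappa$ and set up the iteration. Given a final radius parameter $r_\infty$, let

$$r_j=r_\infty-2^{-j}d,\qquad\delta_j=\tfrac15(r_{j+1}-r_j),\qquad\tau_{j+1}=\tau_j^{3/2}.$$

Suppose that $u$ is admissible on $\Omega(r_j)$ and that $|e_n|\le\tau_j\epsilon^2$ there. At step $j$ we allow two kinds of fresh noise,

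$$N=\tau_j\epsilon f_j(D)Z^j,\qquad\tilde N=\tau_j\epsilon^2\tilde Z^j,\qquad|Z^j_n|,\,|\tilde Z^j_n|\le1.\tag{17}$$

The real even symbol $f_j$ is a rescaled fixed bump of height 1, supported in $r_j<|\theta|<r_j+\delta_j$. The first noise will place the Born edges. The second will destroy transparency outside the window.

On $\Omega(r_j+2\delta_j)$ define

$$U=L^{-1}N,\qquad F=e+(\mathcal D-L)U-\tilde N .$$

Choose a cutoff $\chi_j$ that is supported in $J(r_j+3\delta_j)$ and equals 1 on $J(r_j+4\delta_j)$. Solve $\mathcal DY=W-\chi_jF$ on $J(r_j)$ by Lemma 4.

This $Y$ extends holomorphically to $\Omega(r_j+4\delta_j)$. Indeed, on the diameter of that disc $X=Y/\sigma$ solves

$$X_{n+1}-\lambda_nX_n=G_n,\qquad G_n=(W_n-F_n)/\sigma_{n+1},$$

and $G$ is holomorphic. For $\theta=x+iy$ we have $\ln|\lambda_n|=-y(1+O(\epsilon))$. So for $y\ne0$ the equation has a unique bounded solution, given by a forward or backward geometric series, and this solution is holomorphic. The function $X(x)+iyX'(x)$ solves the equation up to $O(y^2)$. At site $n$ it therefore differs from the bounded solution by at most

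$$C\sum_my^2e^{-|y||n-m|/2}\big(\|X_m\|_{C^1}+\|G_m\|_{C^2}\big).$$

This is $O(|y|)$, so the two half-discs join by Morera's theorem. The kernel is at most $C(1+|n-m|)^{-2}$, which bounds $Y$ on the disc in both the uniform and the summable norms.

The new pair is

$$u+U+Y,\qquad V+N+\tilde N+W.\tag{18}$$

The linear terms in (9) cancel. By (14), the new error is

$$O\big(|U+Y|^2+(|e|+|e^*|)\,|U+Y|\big).$$

Cutoffs and Cauchy estimates cost only fixed powers of $1/\delta_j$. Hence there is a constant $M$, independent of $\epsilon$ and $\tau_0$, such that the following hold with $M_j=M^{j+1}$:

- $\|\chi_jF\|_6\le M_j\tau_j\epsilon^2$.
- The increments in (18) are at most $M_j\tau_j\epsilon$ in $C^6(\Omega(r_{j+1}))$.
- The new error is at most $M_j\tau_j^2\epsilon^2$.

Choose $\tau_0$ so that $M_j\tau_j^{1/2}\le\frac12$ for all $j$ and $\sum M_j\tau_j\le\kappa/3$. Then fix $\eta$ so small that, for $\epsilon\le\eta$, the error (13) is at most $\tau_0\epsilon^2$ and the last term of (12) has $C^6$ norm at most $\kappa\epsilon/3$.

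We run the iteration twice. The first run starts from (12), has $r_\infty=s_4$, and uses no noise. The second starts from the limit of the first and has $r_\infty=q_c$. In it, all $Z^j_n$ and $\tilde Z^j_n$ are uniform in $[-1,1]$, independent of each other and of $t$. Admissibility is preserved throughout, and both runs converge. The final pair satisfies $|V_n|\le C\epsilon$ and has $e=0$ on $\Omega(q_c)$. It remains to verify the assertions of Theorem 2.

*Proof of (a).* Every operation commutes with the shift. Each is also continuous in the product topology, because the series converge uniformly (for the holomorphic extension, use Vitali's theorem). So $V$ is a continuous shift-covariant function of $(t,Z,\tilde Z)$.

The stationary walk (8) satisfies Doeblin's condition. Together with the independent noises it forms a Kolmogorov system. Nontrivial factors of such a system are mixing and have Lebesgue spectrum on functions of mean zero [14]. The mean of $V$ is zero, since each contribution is either centered noise or the gradient of a bounded stationary sequence. ∎

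*Proof of (b).* For $\theta\in J(q_c)$, the relation $\psi_n=u_n\psi_{n-1}$ defines a solution of (1). The current $|\psi_{n-1}|^2\sigma_n$ is conserved, and $\sigma_n=\sin\mu+O(\epsilon)$. Thus $\psi$ and $\bar\psi$ are bounded and linearly independent. On a set of energies where all solutions are bounded, the spectrum is purely absolutely continuous [15]. ∎

*Proof that the Born edges are $\pm E_c$.* By (b) and Lemma 2, every limiting power spectrum is supported in $[-q_c,q_c]$. To find weight near $q_c$, fix a step $j$ of the second run and consider the map

$$F\mapsto\sum_m\int f_j(\theta)e^{i(n-m)\theta}F_m(\theta)\,\frac{d\theta}{2\pi}.$$

It is bounded by a constant times the $C^2$ norm of $F$ on the support of $f_j$. It annihilates $LY$ by telescoping, and it equals $f_j(D)$ on sequences that do not depend on $\theta$.

On the support of $f_j$, the potential before step $j$ equals $L(u-\zeta)+O_j(\epsilon^2)$, and the correction at that step is $W=LY+O_j(\epsilon^2)$. The later steps change $V$ by at most $2M_{j+1}\tau_{j+1}\epsilon$. Therefore

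$$f_j(D)v^\epsilon=\tau_jf_j(D)^2Z^j+O(M_{j+1}\tau_j^{3/2})+O_j(\epsilon).$$

The first term has root mean square $c\tau_j\delta_j^{1/2}$, which dominates the second for large $j$. Hence $\liminf_{\epsilon\to0}\int f_j^2\,dS^\epsilon>0$ for all large $j$. Since $r_j\uparrow q_c$, the claim follows. ∎

*Proof of (c).* Setting $t_0$, $\omega$ and all noises to zero gives a potential $V^0$ of period $4K-1$. By continuity, it lies in the topological support of the law of $V$. For this configuration the second run changes nothing, so $e=0$ on $\Omega(s_4)$. The spectrum of $V^0$ thus contains $[-E_1,E_1]$, where $E_1=2\cos(s_4/2)>E_c$. The almost sure spectrum contains it too, by strong convergence.

Let $\psi$ be a Bloch solution for $V^0$ at energy $E$. For real summable $W$ define the backscattering amplitude

$$B_W(E)=\sum_nW_n\psi_n^2 .$$

On $J(s_4)$ we take $\psi_n=u_n\psi_{n-1}$. There $\psi_n^2$ is proportional to $\xi_{n+1}/\sigma_{n+1}$, and $\sum\psi_n^2(\mathcal DY)_n=0$ for summable $Y$. Call $W$ *allowed* if $B_W=0$ on some interval $J(r_j)$ of the second run.

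Given such a $W$, take $\tilde N=xW$ at step $j$, with $x$ small, and keep the other noises zero. By the last assertion of Lemma 4, the potential receives no correction at that step. The new error is $O(x^2)$ in the summable norm; here $\epsilon$ and $W$ are fixed. Each later step $l$ multiplies this norm by at most $CM_l\tau_l$, and changes the potential in $\ell^1$ by at most $CM_l/\epsilon$ times this norm. So the support contains potentials

$$V^0+\Delta,\qquad\Delta=xW+O(x^2)\ \text{ in }\ell^1.\tag{19}$$

We now apply Kotani's theorem [16]: every potential in the support is reflectionless at almost every $E$ with $\Lambda(E)=0$. This means that the boundary value of the Weyl solution at $+\infty$ is proportional to the complex conjugate of the one at $-\infty$.

Applied to $V^0$, the theorem places almost all these energies inside its bands. We discard the finitely many energies where the Floquet multipliers coincide. At the remaining ones, the Weyl solutions of (19) are the Jost solutions. Hence there is a solution $\tilde\psi=\psi+O(x)$ that is asymptotic to a multiple of $\psi$ at both ends. Its Wronskian with $\psi$ vanishes at both ends, so $\sum\Delta_n\psi_n\tilde\psi_n=0$. Let $x\to0$ along a sequence. We obtain $B_W(E)=0$ for almost every $E$ with $\Lambda(E)=0$.

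It now suffices to find, for each remaining band energy with $|E|>E_c$, an allowed $W$ with $B_W(E)\ne0$. By continuity in $E$, countably many $W$ then cover all these energies.

For $E_c<|E|<E_1$, choose $j$ with $\theta\notin J(r_j)$. Apply Lemma 4 on $J(s_4)$ to a source supported at $n=0$, with $F_0(\theta)\ne0$ and $F_0=0$ on $J(r_j)$. Then $B_W=-F_0\psi_0^2$, as required.

For $|E|\ge E_1$ we modulate the amplitude, phase and mean of the periodic potential. Let $m$ be a real rapidly decreasing sequence with frequencies in $[-5d,5d]$. Let $W^0$ be one of

$$\nabla\big[A(qn)m_n\big],\qquad\nabla\big[A'(qn)m_n\big],\qquad m_n.\tag{20}$$

Since $\omega=0$, the error (13) is $O(\epsilon^3)$. The estimates of the first run then hold with $\tau_0=O(\epsilon)$, so $\mathcal D=L+2\epsilon wa/\zeta+O(\epsilon^2)$.

In the first two cases $W^0=\nabla k$. Both $k$ and $hk$ have frequencies in $[-s_5,s_5]$, because $hk$ is $A^2m$ or $\frac12(A^2)'m$. In the third case, $m$ and $aL^{-1}m$ have frequencies in that interval. By (15) in the first two cases, and by applying $\mathcal D$ to $L^{-1}m$ in the third, we get $W^0=\mathcal DY+O_m(\epsilon^2)$ on $J(q_c-d)$ in the summable norm. Lemma 4 removes the remainder. This gives an allowed $W=W^0+O_m(\epsilon)$ in $\ell^1$.

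Suppose that, along a sequence $\epsilon\to0$, all allowed $W$ have $B_W=0$ at some band energy with $|E|\ge E_1$. Normalize the maximum of the periodic sequence $|\psi_n|$ to 1. A subsequence converges pointwise to a nonzero bounded free solution, for which

$$\psi_n^2=c_0+c_+e^{in\vartheta}+c_-e^{-in\vartheta},\qquad0\le\vartheta\le s_4 .$$

If $\vartheta=0$ we take $c_\pm=0$. This limit annihilates all the sequences (20). Hence the products of $\psi_n^2-\psi_{n-1}^2$ with $A(qn)$ and with $A'(qn)$ have no frequency in $(-5d,5d)$.

The harmonics $e^{ilt}$ of $A$ have nonzero coefficients and the distinct frequencies $\pm\nu,\dots,\pm q$. If $\vartheta>0$, one of them satisfies $lq+\vartheta\in(-5d,5d)$ modulo $2\pi$. Its product with the $c_+$ term can be cancelled only by the product of a single harmonic $l'\ne l$ with the $c_-$ term. Passing from $A$ to $A'$ multiplies these two products by the different factors $il$ and $il'$. Both cancellations can hold only if $c_+=0$. In the same way $c_-=0$. The third sequence in (20) then gives $c_0=0$, a contradiction. This proves (c) for all small $\epsilon$, and completes the proof of Theorem 2. ∎

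The edges can also be seen in the eigenstates of a semi-infinite chain. Almost surely, for almost every value of an extra potential at the end site, spectral averaging [17] gives pure point spectrum with exponentially decaying eigenfunctions on any set where $\Lambda>0$ almost everywhere. Such a chain therefore has purely absolutely continuous spectrum for $|E|<E_c$. Directly beyond, in $E_c<|E|<E_1$, it has a dense set of localized states.

To summarize, a weak family with Born edges $\pm E_c$ and an exactly transparent central window exists if and only if $E_c<\sqrt2$. The threshold comes from the square of the integrated potential, which must have the same frequency gap as the potential itself. The edges $\pm1$ of Ref. [1] lie on the permitted side. Our construction prescribes the position of the edges, but not the rest of the power spectrum. We have not proved that $\Lambda>0$ at every energy outside the window, or that the spectrum there is pure point for the chain infinite in both directions.

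Recently, Vanoni *et al.* [6] studied the complementary geometry, in which a Gaussian potential has no frequencies in $|\theta|<k_0$. Inside the corresponding window they find a fourth-order term for $\mu<\pi-k_0$. This agrees with the obstruction of Lemma 2, since the frequencies of $h^2$ then extend to $2(\pi-k_0)$.

**References**

[1] F. M. Izrailev and A. A. Krokhin, Phys. Rev. Lett. **82**, 4062 (1999); cond-mat/9812209.

[2] I. F. Herbut, cond-mat/0007266; F. M. Izrailev, A. A. Krokhin and N. M. Makarov, Phys. Rep. **512**, 125 (2012).

[3] L. Tessieri, J. Phys. A **35**, 9585 (2002).

[4] E. Gurevich and O. Kenneth, Phys. Rev. A **79**, 063617 (2009).

[5] P. Lugan *et al.*, Phys. Rev. A **80**, 023605 (2009).

[6] C. Vanoni, J. Karcher, M. C. Rechtsman, B. L. Altshuler, P. J. Steinhardt and S. Torquato, arXiv:2509.13502.

[7] J. Avron and B. Simon, Duke Math. J. **50**, 369 (1983).

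[8] L. Hörmander, *The Analysis of Linear Partial Differential Operators I* (Springer, 1983), Theorem 4.3.3.

[9] R. Johnson and J. Moser, Commun. Math. Phys. **84**, 403 (1982).

[10] A. Arroyo, F. Castro and J. Fillman, arXiv:2308.12373; T. VandenBoom, arXiv:1703.01997.

[11] S. Ganeshan, J. H. Pixley and S. Das Sarma, Phys. Rev. Lett. **114**, 146601 (2015); Y. Wang, X. Xia, J. You, Z. Zheng and Q. Zhou, arXiv:2110.00962.

[12] A. Avila, J. Amer. Math. Soc. **28**, 579 (2015).

[13] E. I. Dinaburg and Ya. G. Sinai, Funct. Anal. Appl. **9**, 279 (1975); E. Zehnder, Commun. Pure Appl. Math. **28**, 91 (1975).

[14] I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai, *Ergodic Theory* (Springer, 1982).

[15] B. Simon, Proc. Amer. Math. Soc. **124**, 3361 (1996); D. Damanik, arXiv:1410.2445, Sec. 2.

[16] S. Kotani, Commun. Math. Phys. **97**, 443 (1985). For the lattice, see B. Simon, Commun. Math. Phys. **89**, 227 (1983); for closedness of the reflectionless class, see C. Remling, Ann. Math. **174**, 125 (2011).

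[17] S. Kotani, Contemp. Math. **50**, 277 (1986); B. Simon and T. Wolff, Commun. Pure Appl. Math. **39**, 75 (1986).
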